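\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bk}{\mathbf k}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\vol}{vol}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Counting orders in number fields of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
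Let $K$ be a number field of degree $n$. We prove an asymptotic formula, with explicit exponents and a power-saving error term, for the number $N_K(B)$ of orders of $K$ of absolute discriminant at most $B$. The exponents were previously known only for $n\le5$. For $n\ge7$ we obtain $N_K(B)\sim C_KB^{\alpha_n/2}$, where $\alpha_n=\max_d\frac{d(n-1-d)+1}{n-1+d}\sim(3-2\sqrt2)n$. For $n=6$ we obtain $N_K(B)\sim C_KB^{1/2}(\log B)^{r_2}$, where $r_2$ is the number of Galois orbits on unordered pairs of embeddings of $K$. The results also hold for subrings of $\Z^n$.
\end{abstract}

\section{Introduction}

Let $K$ be an \'etale $\Q$-algebra of degree $n\ge2$, such as a number field or $\Q^n$, and let $\cO_K$ be its maximal order. An \emph{order} is a subring of $\cO_K$ of finite index containing $1$. Let $a_K(k)$ be the number of orders of index $k$, and put
\[
\eta_K(s)=\sum_{k\ge1}\frac{a_K(k)}{k^s}=\prod_p\eta_{K,p}(s),\qquad
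N_K(B)=\#\{\text{orders }\cO:|\disc\cO|\le B\}.
\]
Since $\disc\cO=[\cO_K:\cO]^2\disc K$, the number $N_K(B)$ is the sum of $a_K(k)$ over $k\le(B/|\disc K|)^{1/2}$. Let $r_2$ be the number of Galois orbits on two-element subsets of $\operatorname{Hom}(K,\overline\Q)$.

Throughout, $m=n-1$. With $d$ ranging over integers, define
\[
c_n=\max_{0\le d\le m}\frac{d(m-d)}{m+d},\qquad
\alpha_n=\begin{cases}1,&n\le5,\\[2pt]
\displaystyle\max_{0\le d\le m}\frac{d(m-d)+1}{m+d},&n\ge6.\end{cases}
\]
Both are $(3-2\sqrt2)n+O(1)$, and $c_n<\alpha_n$. In terms of $k=m+d$, the last fraction is $3m-k-(2m^2-1)/k$. Since $k(k+1)\ne2m^2-1$ by parity, it has a unique maximizer $d=d_n$, and $m+d_n$ is the integer nearest to $\sqrt{2m^2-1}$. The same fraction equals $d-(2d^2-1)/(m+d)$, which shows that $1=\alpha_6<\alpha_7<\alpha_8<\cdots$.

\subsection{Previous results}

The theory of du Sautoy and Grunewald \cite{dSG} implies that $N_K(B)\sim CB^{a}(\log B)^{b}$ for some exponents $a,b$, but does not determine them. Kaplan, Marcinek and Takloo-Bighash \cite[Theorem 2]{KMT} proved that
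\[
N_K(B)\sim C_KB^{1/2}(\log B)^{r_2-1}\qquad(n\le5),
\]
extending work of Datskovsky--Wright \cite{DW} on cubic fields, Nakagawa \cite{Na} on quartic fields, and Liu \cite{Liu} on $\Z^n$ with $n\le4$. For $n\ge6$ they proved
\begin{equation}\label{eq:KMT}
B^{1/2}(\log B)^{r_2-1}\ll N_K(B)\ll_\epsilon B^{\frac12\left(\frac n2-\frac76\right)+\epsilon}.
\end{equation}
To our knowledge this is still the best upper bound; see the recent account of Blas Pereda and Sulca \cite{BS}. Sulca \cite{Su} proved that the abscissa of convergence of $\eta_K$ depends only on $n$.

The best lower bounds come from Brakenhoff's observation \cite{Br} that every lattice between $\Z+p^2\cO_K$ and $\Z+p\cO_K$ is an order. Building on \cite{Br} and \cite{AKKM}, Isham \cite{Is} showed that $\Z^n$ has $\gg X^{\alpha_n}$ subrings of index at most $X$, and that each Euler factor has abscissa of convergence at least $c_n$. For $\Z^6$, Chinta and Takloo-Bighash observed that these lattices force an extra logarithm, giving the lower bound $X(\log X)^{15}$; see \cite[\S3]{IK}.\footnote{This is what the proof in \cite{IK}, comparison with a pole of order $16$, gives. The limit displayed in the arXiv version of that statement should have exponent $14$ in place of $15$.}

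\subsection{New results}

\begin{mainthm}\label{thm:A}
Let $K$ be an \'etale $\Q$-algebra of degree $n\ge2$. There are $\delta=\delta(n)>0$ and a real polynomial $\mathcal P_K$ with positive leading coefficient such that
\[
N_K(B)=B^{\alpha_n/2}\,\mathcal P_K(\log B)+O_K\big(B^{\alpha_n/2-\delta}\big),\qquad
\deg\mathcal P_K=\begin{cases}r_2-1,&n\le5,\\ r_2,&n=6,\\0,&n\ge7.\end{cases}
\]
For $n\ge7$ the constant $\mathcal P_K$ equals
\[
\frac{|\disc K|^{-\alpha_n/2}}{d_n(m-d_n)+1}\prod_p\Big(1-\frac1p\Big)\eta_{K,p}(\alpha_n).
\]
\end{mainthm}

Theorem \ref{thm:A} is new for every $n\ge6$; the proof also recovers the known cases. Taking $K=\Q^n$, the number of subrings of $\Z^n$ of index at most $X$ is asymptotic to $CX(\log X)^{15}$ for $n=6$, and to $C_nX^{\alpha_n}$ for $n\ge7$. The following table compares the true exponent with the one in \eqref{eq:KMT}.
\[
\renewcommand{\arraystretch}{1.25}
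\begin{array}{c|ccccccc}
n&6&7&8&9&10&11&n\to\infty\\\hline
n/2-7/6&11/6&7/3&17/6&10/3&23/6&13/3&\sim0.5\,n\\
\alpha_n&1&9/8&13/10&16/11&21/13&25/14&\sim0.1715\ldots n
\end{array}
\]

We also determine the maximal order of the coefficients, and the local abscissae.

\begin{mainthm}\label{thm:B}
For every \'etale $\Q$-algebra $K$ of degree $n\ge2$,
\[
\limsup_{k\to\infty}\frac{\log a_K(k)}{\log k}=c_n .
\]
For every prime $p$, the abscissa of convergence of $\eta_{K,p}$ is $c_n$.
\end{mainthm}

The upper bounds here are new for $n\ge5$. The bounds for the limit superior given in \cite{KMT} are $19/20$ for $n=5$ (whereas $c_5=2/3$) and $n/2-5/3$ for $n\ge6$. In both theorems $K$ is fixed, and we claim no uniformity in $K$.

\subsection{Method}

Counting orders through their generating tuples turns the problem into a question about the singularities of an $S_n$-stable ideal $J$ on $(\A^g)^n$. (For $g=2$ this is the ideal whose blow-up is Haiman's isospectral Hilbert scheme; its log canonical threshold was studied by Scala \cite{Sc}. We take $g\ge n$.) We need an inequality for all divisors over $(\A^g)^n$, stated in \S\ref{sec:geom}, and prove it in three steps.
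\begin{enumerate}
\item It suffices to treat $S_n$-invariant divisors (\S\ref{sec:sym}).
\item The order attached to an invariant divisor is in uniform position, much as in Harris's approach to Castelnuovo theory. This forces two families of equations for closure under multiplication to be independent (\S\ref{sec:diff}). We describe orders by elementary divisors, as in \cite{Vo,BS}.
\item An elementary inequality shows that these equations already give the sharp exponent (\S\ref{sec:lin}).
\end{enumerate}
Section \ref{sec:eq} analyses the case of equality, and \S\ref{sec:count} deduces Theorems \ref{thm:A} and \ref{thm:B}.

\section{The geometric statement}\label{sec:geom}

Fix an integer $g\ge n$ and put $h=\lceil m/2\rceil$. Let $X=(\A^g)^n$, with coordinates $x_{P,r}$ for $P\in[n]=\{1,\dots,n\}$ and $1\le r\le g$. The group $S_n$ permutes the $n$ points. For nonempty $I\subset[n]$, let $J_I$ be the ideal generated by all determinants
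\[
\det\big(f_j(x_{P,1},\dots,x_{P,g})\big)_{P\in I,\ 1\le j\le|I|},
\]
where the $f_j$ are monomials in $g$ variables, the monomial $1$ included. Put
\[
J=J_{[n]},\qquad \fd=\sum_{|I|=2}J_I,\qquad \ff=\prod_{|I|=h+1}J_I .
\]
These three ideals are homogeneous and $S_n$-stable. The zero locus of $J$ is the set where two of the points coincide. It contains the zero loci of $\fd$ and $\ff$.

Let $V$ be a discrete valuation ring with uniformizer $t$, and take a $V$-point of $X$ whose $n$ components are distinct. The vectors $x_r=(x_{P,r})_P$ generate a subalgebra
\[
R=V[x_1,\dots,x_g]\subset V^n
\]
of finite colength. It is spanned by the monomials in the $x_r$. Writing $R_I$ for its projection to $V^I$, we therefore have
\begin{equation}\label{eq:JI}
\ord J_I=\length(V^I/R_I).
\end{equation}
Set
\[
e=\ord J,\qquad \mu=\frac{\ord\ff}{h\binom n{h+1}} .
\]
Call $R$ \emph{local} if $R\subset V\cdot1+tV^n$. This is equivalent to $\ord\fd\ge1$.

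\begin{lemma}\label{lem:mu}
If $R$ is local, then $e\ge n-1$ and $\mu\ge1$. If moreover $\mu=1$, then $t^2V^n\subset R$.
\end{lemma}

\begin{proof}
We have $R_I\subset V\cdot1+tV^I$, so $\ord J_I\ge|I|-1$. This proves the first statement. If $\mu=1$, then $R_I=V\cdot1+tV^I$ whenever $|I|=h+1$. Given $P$, write $[n]\setminus\{P\}=I_1\cup I_2$ with $|I_1|=|I_2|=h$. For $j=1,2$, some element of $R$ has coordinate $t$ at $P$ and vanishes on $I_j$. The product of these two elements is $t^2$ times the $P$-th standard basis vector.
\end{proof}

In \S\S\ref{sec:geom}--\ref{sec:eq} we now work over $\C$. A \emph{divisor over $X$} is a prime divisor $E$ on a smooth variety $Y$ with a proper birational morphism $Y\to X$. Its log discrepancy is $A(E)=1+\ord_EK_{Y/X}$. The construction above, applied to $V=\cO_{Y,E}$, gives a ring $R(E)$ and numbers $e(E)$ and $\mu(E)$. Define the integer
\[
D(E)=g\,e(E)-A(E).
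\]
As \S\ref{sec:count} will make precise, $E$ accounts for $O(p^{D(E)})$ orders of index $p^{e(E)}$.

\begin{theorem}\label{thm:geom}
Every divisor $E$ over $X$ satisfies
\begin{align}
D(E)&\le c_n\,e(E),\label{eq:G0}\\
D(E)+\mu(E)&\le\alpha_n\,e(E)\qquad\text{if }n\ge6.\label{eq:G1}
\end{align}
\end{theorem}

We will use the following standard fact \cite[\S2.3]{KM}. An inequality $A(E)\ge\sum_jq_j\ord_E\fa_j$, with ideals $\fa_j$ and rational $q_j\ge0$, holds for all divisors over a smooth variety as soon as it holds for the prime divisors on one log resolution of $\prod\fa_j$.

\section{Reduction to invariant divisors}\label{sec:sym}

Call $E$ \emph{invariant} under a group $G$ acting on $X$ if the valuation $\ord_E$ is $G$-invariant. The next lemma is known; compare Zhuang \cite[Lemma 4.8]{Zh}. We include the proof, which combines tie-breaking with the argument for the Koll\'ar--Shokurov connectedness theorem.

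\begin{lemma}\label{lem:sym}
Let a finite group $G$ act linearly on a complex affine space $X$. Let $\fa$ be a nonzero proper homogeneous $G$-stable ideal. Then the maximum of $\ord_E(\fa)/A(E)$ over all divisors over $X$ is attained by a $G$-invariant divisor.
\end{lemma}

\begin{proof}
Functorial principalization \cite[Theorem 3.35]{Ko} gives a composite $\pi:Y\to X$ of blow-ups in smooth $G$-stable centres, possibly of codimension one, with $\fa\cO_Y=\cO_Y(-\sum N_iE_i)$. Here the $E_i$ are the strict transforms of the components of the exceptional divisors of the blow-ups, and they have simple normal crossings. The components coming from one blow-up are disjoint and are permuted by $G$. Hence \emph{distinct $E_i$ in one $G$-orbit are disjoint}. Since $\pi$ is a composite of such blow-ups, there are rational $q_i>0$, constant on orbits, such that $-\sum q_iE_i$ is $\pi$-ample. Write $A_i=A(E_i)$. Ampleness is an open condition, so we may assume that $q_i/A_i$ takes different values on different orbits.

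The maximum in question is $\max_iN_i/A_i$. The union of the $\pi(E_i)$ over the maximizing $i$ is the non-klt locus of $\fa$ at its log canonical threshold. This closed set is independent of $\pi$, so it is stable under scaling and contains $0$. Replace $X$ by a $G$-stable neighbourhood of $0$ on which only the $E_i$ with $0\in\pi(E_i)$ survive. The maximum is unchanged.

For small rational $\epsilon>0$, the $E_i$ that maximize $(N_i+\epsilon q_i)/A_i$ form a single orbit, and they also maximize $N_i/A_i$. Let $Z$ be their sum. Let $F$ be the positive multiple of $\sum(N_i+\epsilon q_i)E_i$ whose coefficient is $A_i$ for $E_i\subset Z$ and less than $A_i$ otherwise. Then
\[
K_{Y/X}-\lfloor F\rfloor=\Gamma-Z,
\]
where $\Gamma$ is effective and $\pi$-exceptional and has no component in common with $Z$. As $-F$ is $\pi$-ample, relative Kawamata--Viehweg vanishing \cite[Corollary 2.68]{KM} gives $R^1\pi_*\cO_Y(\Gamma-Z)=0$. Therefore
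\[
\cO_X=\pi_*\cO_Y(\Gamma)\longrightarrow\pi_*\cO_Z(\Gamma)=\bigoplus_{E_i\subset Z}\pi_*\cO_{E_i}(\Gamma)
\]
is surjective. Each summand contains $\pi_*\cO_{E_i}$ and so has nonzero stalk at $0$. A cyclic module over a local ring is indecomposable. Hence $Z$ has only one component, and that component is $G$-invariant.
\end{proof}

\section{Bounding $D(E)$ by elementary divisors}\label{sec:diff}

Let $E$ be a divisor over $X$. Put $V=\cO_{Y,E}$ and $R=R(E)$. Let $t$ be a uniformizer and $\kappa$ the residue field, and denote reduction modulo $t$ by a bar. Apply the elementary divisor theorem to $R/V\cdot1\subset V^n/V\cdot1$. It gives a basis $u_0=1,u_1,\dots,u_m$ of $V^n$ and integers $0=\lambda_0\le\lambda_1\le\dots\le\lambda_m$ with
\[
R=\bigoplus_{i=0}^mV\,t^{\lambda_i}u_i,\qquad e(E)=\lambda_1+\dots+\lambda_m .
\]
Call such a basis \emph{adapted}.

\begin{lemma}[Uniform position]\label{lem:unif}
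Suppose that $m\ge2$ and $E$ is $S_n$-invariant. Then $\mu(E)=(\lambda_1+\dots+\lambda_h)/h$. Moreover, there is an adapted basis for which
\[
U=\langle\bar u_0,\dots,\bar u_{m-2}\rangle\subset\kappa^n
\]
contains no nonzero vector with at most two nonzero coordinates.
\end{lemma}

\begin{proof}
By \eqref{eq:JI},
\begin{equation}\label{eq:minors}
\ord_EJ_I=\min_{\substack{T\subset\{0,\dots,m\}\\|T|=|I|}}\Big(\sum_{i\in T}\lambda_i+\ord_E\det(u_{i,P})_{i\in T,\,P\in I}\Big).
\end{equation}
This is at least $\lambda_0+\dots+\lambda_{|I|-1}$. Equality holds for some $I$ of each size, since the $\bar u_i$ are independent. By invariance it holds for every $I$. This gives the formula for $\mu(E)$.

Let $U_-$ be the span of $\bar u_0$ and the $\bar u_i$ with $\lambda_i<\lambda_{m-2}$. Let $U_+$ be the span of the $\bar u_i$ with $\lambda_i\le\lambda_{m-2}$. Take $I$ with $|I|=m-1$, and a set $T$ attaining the minimum in \eqref{eq:minors}. Then $\sum_{i\in T}\lambda_i=\lambda_0+\dots+\lambda_{m-2}$, and the $\bar u_i$ with $i\in T$ project to a basis of $\kappa^I$. The set $T$ contains every $i$ with $\lambda_i<\lambda_{m-2}$ and no $i$ with $\lambda_i>\lambda_{m-2}$. So the projection to $\kappa^I$ is surjective on $U_+$ and injective on $U_-$. (If $\lambda_{m-2}=0$, then $U_-=\kappa\cdot1$ and injectivity is clear.)

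Consider the Grassmannian of $(m-1)$-dimensional spaces $U$ with $U_-\subset U\subset U_+$. By the above, those that project isomorphically to $\kappa^I$ form a nonempty open set. Since $\kappa$ is infinite, one $U$ works for all $I$ of size $m-1=n-2$. This $U$ contains no nonzero vector supported on two coordinates. An invertible $V$-linear change among the $u_i$ with $i\ge1$ and $\lambda_i=\lambda_{m-2}$ keeps the basis adapted, and a suitable one makes $\bar u_0,\dots,\bar u_{m-2}$ span $U$.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $U\subset\kappa^n$ be a subspace containing no nonzero vector with at most two nonzero coordinates. Let $H$ be a linear endomorphism of $\kappa^n$ with $H(1)=0$. If
\[
\partial H(y,z):=H(y)z+yH(z)-H(yz)\in U\qquad\text{for all }y,z\in\kappa^n,
\]
then $H=0$.
\end{lemma}

\begin{proof}
Let $\varepsilon_P$ be the standard idempotents. For $P\ne Q$, the vector
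\[
\partial H(\varepsilon_P,\varepsilon_Q)=H(\varepsilon_P)_Q\,\varepsilon_Q+H(\varepsilon_Q)_P\,\varepsilon_P
\]
lies in $U$, so it is zero. Thus $H$ is diagonal, and $H(1)=0$ forces $H=0$.
\end{proof}

Write $y_+=\max(y,0)$. For $m\ge2$ define
\[
\Phi(\lambda)=\sum_{1\le i<l\le m}(\lambda_l-\lambda_i)-\sum_{l\in\{m-1,m\}}\ \sum_{1\le i\le j\le m}(\lambda_l-\lambda_i-\lambda_j)_+ .
\]

\begin{proposition}\label{prop:Phi}
Every divisor $E$ over $X$ satisfies $D(E)\le\sum_{1\le i<l\le m}(\lambda_l-\lambda_i)$. If $m\ge2$ and $E$ is $S_n$-invariant, then $D(E)\le\Phi(\lambda)$.
\end{proposition}

\begin{proof}
\emph{Step 1: differential forms.} Let $\Omega=\Omega_{V/\C}+V\,\dd t/t$ be the module of forms with a logarithmic pole along $E$. It is a $V$-lattice of rank $ng$ in $\Omega_{\C(X)/\C}$, and
\begin{equation}\label{eq:log}
\dd(t^\nu V)\subset t^\nu\Omega\qquad(\nu\in\Z).
\end{equation}
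By the definition of $A(E)$, the form $\bigwedge_{P,r}\dd x_{P,r}$ generates $t^{A(E)}\bigwedge^{ng}\Omega$.

We differentiate vectors coordinatewise. Then $\dd u_0=0$, and $\dd u_i=\sum_{l=0}^m\psi_{li}u_l$ with $\psi_{li}\in\Omega$ for $1\le i\le m$. Put
\[
M=\Omega+\sum_{l,i}V\,t^{\lambda_i-\lambda_l}\psi_{li}.
\]
Since $x_r\in R$, we can write $x_r=\sum_iy_{ri}t^{\lambda_i}u_i$ with $y_{ri}\in V$. Then
\[
\dd x_r=\sum_{l=0}^m\xi_{rl}\,t^{\lambda_l}u_l,\qquad
\xi_{rl}=t^{-\lambda_l}\dd(t^{\lambda_l}y_{rl})+\sum_{i=1}^my_{ri}t^{\lambda_i-\lambda_l}\psi_{li}\in M.
\]
The matrix with columns $t^{\lambda_l}u_l$ has determinant of order $e(E)$. Hence
\[
\textstyle\bigwedge_{P,r}\dd x_{P,r}\in t^{g\,e(E)}\bigwedge^{ng}M=t^{g\,e(E)-\length(M/\Omega)}\bigwedge^{ng}\Omega,
\]
and therefore
\begin{equation}\label{eq:DM}
D(E)\le\length(M/\Omega).
\end{equation}

Let $\Lambda$ be the free $V$-module on symbols $H_{li}$, where $0\le l\le m$ and $1\le i\le m$. Let
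\[
\Lambda'=\bigoplus_{l,i}V\,t^{-(\lambda_l-\lambda_i)_+}H_{li}\subset\Lambda\otimes\C(X).
\]
Let $\varphi$ be the $\C(X)$-linear map with $\varphi(H_{li})=\psi_{li}$. Then $\varphi(\Lambda)\subset\Omega$ and $M=\Omega+\varphi(\Lambda')$. So $M/\Omega$ is a quotient of $\Lambda'/\Lambda$, which has length $\sum_{1\le i<l\le m}(\lambda_l-\lambda_i)$. This proves the first assertion.

\emph{Step 2: relations from the Leibniz rule.} Write $u_iu_j=\sum_l\gamma_{ij}^lu_l$ with $\gamma_{ij}^l\in V$. Since $R$ is a ring,
\begin{equation}\label{eq:ring}
\ord_E\gamma_{ij}^l\ge\nu_{ij}^l:=\lambda_l-\lambda_i-\lambda_j\qquad(0\le i,j,l\le m).
\end{equation}
For $i,j\ge1$, differentiate $u_iu_j=\sum_l\gamma_{ij}^lu_l$ and compare coefficients of $u_l$. This gives $\dd\gamma_{ij}^l=\varphi(L_{ij}^l)$, where
\[
L_{ij}^l=\sum_{k=0}^m\big(\gamma_{kj}^lH_{ki}+\gamma_{ik}^lH_{kj}\big)-\sum_{k=1}^m\gamma_{ij}^kH_{lk}\in\Lambda .
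\]
Put $\nu=\nu_{ij}^l$. By \eqref{eq:ring}, the elements $t^{-\nu}\gamma_{kj}^l$, $t^{-\nu}\gamma_{ik}^l$ and $t^{-\nu}\gamma_{ij}^k$ have orders at least $\lambda_i-\lambda_k$, $\lambda_j-\lambda_k$ and $\lambda_k-\lambda_l$, respectively. Together with \eqref{eq:log} and \eqref{eq:ring}, this gives
\begin{equation}\label{eq:rel}
t^{-\nu}L_{ij}^l\in\Lambda',\qquad\varphi(t^{-\nu}L_{ij}^l)=t^{-\nu}\dd\gamma_{ij}^l\in\Omega .
\end{equation}

\emph{Step 3: independence of the relations.} Now let $E$ be invariant, and choose the basis as in Lemma \ref{lem:unif}. We claim that the elements
\begin{equation}\label{eq:basis}
L_{ij}^l\qquad(l\in\{m-1,m\},\ 1\le i\le j\le m)
\end{equation}
form a basis of $\Lambda$. Their number is $m(m+1)$, the rank of $\Lambda$.

Regard the $H_{li}$ as the matrix coordinates, in the basis $(\bar u_i)$, on the space of endomorphisms $H$ of $\kappa^n$ with $H(1)=0$. Then $\bar L_{ij}^l(H)$ is the coefficient of $\bar u_l$ in $\partial H(\bar u_i,\bar u_j)$. The map $\partial H$ is symmetric and bilinear, and $\partial H(1,\cdot)=0$. So if the reductions of all the forms \eqref{eq:basis} vanish at $H$, then $\partial H$ takes values in $U$, and $H=0$ by Lemma \ref{lem:rigid}. The claim follows from Nakayama's lemma.

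Let $\Lambda''$ be the span of the elements $t^{-(\nu_{ij}^l)_+}L_{ij}^l$, with indices as in \eqref{eq:basis}. By the claim, $\Lambda\subset\Lambda''$ and $\length(\Lambda''/\Lambda)=\sum(\nu_{ij}^l)_+$. By \eqref{eq:rel}, $\Lambda''\subset\Lambda'$ and $\varphi(\Lambda'')\subset\Omega$. Thus $M/\Omega$ is a quotient of $\Lambda'/\Lambda''$, which has length $\Phi(\lambda)$. Now apply \eqref{eq:DM}.
\end{proof}

\section{An elementary inequality}\label{sec:lin}

\begin{proposition}\label{prop:lin}
Let $(\theta,b)=(c_n,0)$ with $m\ge2$, or $(\theta,b)=(\alpha_n,1)$ with $m\ge5$. For all real $0\le\lambda_1\le\dots\le\lambda_m$,
\[
\Phi(\lambda)+\frac bh\sum_{i=1}^h\lambda_i\le\theta\sum_{i=1}^m\lambda_i .
\]
\end{proposition}

\begin{proof}
Choose $d$ attaining the maximum that defines $\theta$, and put $a=m-d$. Comparing $d=0$ with $d=1$, and $d$ with $m-d$, shows that $1\le d\le m/2$. So $h\le a\le m-1$. The function
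\[
f(x)=\theta(2m-x)-x(m-x)-b
\]
is nonnegative at the integers $0\le x\le m$, and $f(a)=0$. The inequalities $f(a\pm1)\ge f(a)$ say that
\[
\tau:=\tfrac12(m+1+\theta)-a\in[0,1].
\]
We will find weights $w_{ij}\in[0,2]$, for $1\le i\le j\le a$, such that
\begin{gather}
\sum_{i\le j}w_{ij}(\lambda_i+\lambda_j)=\sum_{i=1}^a(m+1+\theta-2i)\lambda_i-\frac bh\sum_{i=1}^h\lambda_i\quad\text{identically in }\lambda,\label{eq:w1}\\
W_1:=\sum_{i\le j}\min(1,w_{ij})\ge m-1-\theta.\label{eq:w2}
\end{gather}
Let $W=\sum w_{ij}$. Setting all $\lambda_i=1$ in \eqref{eq:w1} and using $f(a)=0$ gives $W=\theta m-b$.

\emph{The weights suffice.} We have $y_+\ge wy$ for every real $y$ and every $w\in[0,1]$. Apply this to the terms $(\lambda_l-\lambda_i-\lambda_j)_+$ of $\Phi$ with $j\le a$. Use the weight $\min(1,w_{ij})$ for $l=m$, and $w_{ij}-\min(1,w_{ij})$ for $l=m-1$. Discard the terms with $j>a$. Since $\sum_{i<l}(\lambda_l-\lambda_i)=\sum_i(2i-m-1)\lambda_i$, identity \eqref{eq:w1} gives
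\[
\Phi(\lambda)+\frac bh\sum_{i=1}^h\lambda_i-\theta\sum_{i=1}^m\lambda_i
\le\sum_{i=a+1}^m(2i-m-1-\theta)\lambda_i-W_1\lambda_m-(W-W_1)\lambda_{m-1}.
\]
The coefficients $2i-m-1-\theta$ with $i>a$ are at least $2-2\tau\ge0$. Their sum is $(a-\theta)(m-a)=W$. Replacing $\lambda_i$ by $\lambda_{m-1}$ for $a<i<m$, we find that the right side is at most
\[
(m-1-\theta-W_1)(\lambda_m-\lambda_{m-1})\le0 .
\]

\emph{Construction of the weights.} If $m=4$, then $b=0$, $\theta=2/3$ and $a=2$. The weights $w_{11}=4/3$, $w_{12}=1$, $w_{22}=1/3$ satisfy \eqref{eq:w1}, and $W_1=7/3=m-1-\theta$.

Let $m\ne4$. For $1\le i,j\le a$ put
\[
\omega_{ij}=\mathbf 1_{i+j\le a}+\tau\,\mathbf 1_{i+j=a+1}-\frac b{2h}\,\mathbf 1_{i+j=h+1}.
\]
Then $\omega_{ij}\in[0,1]$. This is clear if $b=0$ or $h<a$. If $b=1$ and $h=a$, then $2a\le m+1$, so $\tau\ge\theta/2\ge1/2\ge b/(2h)$. Put $w_{ii}=\omega_{ii}$, and $w_{ij}=2\omega_{ij}$ for $i<j$. The coefficient of $\lambda_i$ on the left of \eqref{eq:w1} is
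\[
2\sum_{j=1}^a\omega_{ij}=2(a-i+\tau)-\frac bh\mathbf 1_{i\le h}=m+1+\theta-2i-\frac bh\mathbf 1_{i\le h}.
\]
So \eqref{eq:w1} holds.

It remains to check \eqref{eq:w2}. For $m\ge9$ we have $m^2-7m-12\ge b$, and hence
\[
\theta\ge\frac{3(m-3)+b}{m+3}\ge\frac{2(m-1)+b}{m+2}.
\]
This gives $W_1\ge W/2=(\theta m-b)/2\ge m-1-\theta$. The ten remaining cases are listed below.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|cccccc|cccc}
&\multicolumn{6}{c|}{b=0}&\multicolumn{4}{c}{b=1}\\
m&2&3&5&6&7&8&5&6&7&8\\\hline
\theta&\frac13&\frac12&\frac67&1&\frac65&\frac{15}{11}&1&\frac98&\frac{13}{10}&\frac{16}{11}\\
a&1&2&3&4&4&5&3&4&4&5\\
\tau&\frac23&\frac14&\frac37&0&\frac35&\frac2{11}&\frac12&\frac1{16}&\frac{13}{20}&\frac5{22}\\\hline
W_1&\frac23&\frac32&\frac{23}7&4&6&\frac{76}{11}&3&\frac{49}{12}&6&\frac{157}{22}\\
m-1-\theta&\frac23&\frac32&\frac{22}7&4&\frac{24}5&\frac{62}{11}&3&\frac{31}8&\frac{47}{10}&\frac{61}{11}
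\end{array}
\]
In every column $W_1\ge m-1-\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
If $n=2$, then $J$ is the ideal of the diagonal, which is smooth of codimension $g$. So $A(E)\ge g\,e(E)$, which is \eqref{eq:G0}.

Let $n\ge3$. With $(\theta,b)$ as in Proposition \ref{prop:lin}, the desired inequality is
\begin{equation}\label{eq:lc}
A(E)\ge(g-\theta)\ord_EJ+\frac b{h\binom n{h+1}}\ord_E\ff .
\end{equation}
Since $g\ge n>\theta$, the right side is a positive multiple of $\ord_E(J^k\ff^{k'})$ for some integers $k>0$ and $k'\ge0$. By Lemma \ref{lem:sym}, it suffices to prove \eqref{eq:lc} for $S_n$-invariant $E$. For these it follows from Lemma \ref{lem:unif} and Propositions \ref{prop:Phi} and \ref{prop:lin}.
\end{proof}

\section{The case of equality}\label{sec:eq}

\begin{proposition}\label{prop:crit}
Let $n\ge2$, and let $E$ be a divisor over $X$ with $e(E)>0$. Then $D(E)+1\le\alpha_ne(E)$. If equality holds, then one of the following is true:
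\begin{enumerate}
\item[(a)] $n\le6$ and $e(E)=1$;
\item[(b)] $n\ge6$, $\ord_E\fd\ge1$, $\mu(E)=1$ and $e(E)=m+d_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Partition $[n]$ into blocks $I$, putting $P$ and $Q$ in the same block when the corresponding points of $V^g$ agree modulo $t$. For points in different blocks, the kernels of the evaluation maps $V[T_1,\dots,T_g]\to V$ are comaximal. Hence $R=\prod_IR_I$, and each $R_I$ is local.

Let $\mathcal B$ be the set of blocks with at least two elements. For $I\in\mathcal B$, let $e_I$ and $\mu_I$ be the invariants of $R_I\subset V^I$, defined as in \S\ref{sec:geom} with $|I|$ in place of $n$. Then $e(E)=\sum_{I\in\mathcal B}e_I$, so $\mathcal B$ is nonempty.

Inequality \eqref{eq:lc} holds over each factor $(\A^g)^I$ of $X$ with $I\in\mathcal B$. A product of log resolutions is a log resolution. So the inequality obtained by adding the right sides holds for all divisors over $X$. Use \eqref{eq:G0} for $|I|\le5$ and \eqref{eq:G1} for $|I|\ge6$. This gives
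\begin{equation}\label{eq:blocks}
D(E)\le\sum_{I\in\mathcal B,\ |I|\le5}c_{|I|}e_I+\sum_{I\in\mathcal B,\ |I|\ge6}(\alpha_{|I|}e_I-\mu_I).
\end{equation}
Put $\rho_k=c_k+1/(k-1)$ for $2\le k\le5$, and $\rho_k=\alpha_k$ for $k\ge6$. Thus $(\rho_2,\dots,\rho_5)=(1,\frac56,\frac56,\frac{11}{12})$. For $2\le k\le n$ we have $\rho_k\le\alpha_n$, with equality only if $k=2$ and $n\le6$, or $k=n\ge6$. By Lemma \ref{lem:mu}, $e_I\ge|I|-1$ and $\mu_I\ge1$. Therefore
\[
D(E)\le\sum_{I\in\mathcal B}(\rho_{|I|}e_I-1)\le\alpha_ne(E)-1 .
\]

Suppose equality holds. Then $\mathcal B=\{I\}$ with $\rho_{|I|}=\alpha_n$. If $|I|=2$, then $n\le6$, and \eqref{eq:blocks} gives $D(E)\le0$. So $e(E)=1$, which is (a).

Otherwise $I=[n]$ and $n\ge6$. Then $R$ is local, and \eqref{eq:blocks} forces $\mu(E)=1$. By Lemma \ref{lem:mu}, each of $\lambda_1,\dots,\lambda_m$ is $1$ or $2$. If $d$ of them equal $2$, then $e(E)=m+d$, and the first part of Proposition \ref{prop:Phi} gives $D(E)\le d(m-d)$. Hence $d(m-d)+1\ge\alpha_n(m+d)$. So $d=d_n$, which is (b).
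\end{proof}

Call $E$ \emph{critical} if $e(E)>0$ and $D(E)+1=\alpha_ne(E)$.

\section{Counting orders}\label{sec:count}

Take $g=n$, and write $\cO_p=\cO_K\otimes\Z_p$. Then $\eta_{K,p}(s)=\sum_R[\cO_p:R]^{-s}$, the sum being over the orders $R$ of $\cO_p$. Implied constants may depend on $K$.

\subsection{From orders to integrals}

Let $\sigma_1,\dots,\sigma_n$ be the homomorphisms $K\to\C$, and let $v_1,\dots,v_n$ be a $\Z$-basis of $\cO_K$. The substitution $x_{P,r}=\sum_i\sigma_P(v_i)z_{i,r}$ is an invertible linear change of coordinates on $X$. The coordinates $z_{i,r}$ define a model $X_K$ of $X$, which is an affine space over $\Z$. We identify $X_K(\Z_p)$ with $\cO_p^g$ by $x_r=\sum_iz_{i,r}v_i$, and give it Haar measure of total mass $1$.

Galois conjugation permutes the linear forms $x_{P,r}$ through $S_n$. So $J$, $\fd$ and $\ff$ are defined over $\Q$ in the coordinates $z$. Fix finite generating sets for them in $\Z[z]$, and let $\ord_x$ denote the least valuation of these generators at $x\in\cO_p^g$. For $J$ we take the determinants, in the basis $(v_i)$, of the $n$-tuples of monomials in $x_1,\dots,x_g$ with all exponents less than $n$. These suffice by the Cayley--Hamilton theorem. For every $p$, and every $x$ outside the null set where $J$ vanishes,
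\[
R_x=\Z_p[x_1,\dots,x_g]\quad\text{is an order of index }p^{\ord_xJ}.
\]
For all but finitely many $p$, there is a finite unramified extension $V$ of $\Z_p$ with $\cO_p\otimes V\cong V^n$, and our generators of $\fd$ and $\ff$ generate the same ideals of $V[z]$ as those of \S\ref{sec:geom}. For these $p$, Lemma \ref{lem:mu} applied to $R_x\otimes V$ gives
\begin{equation}\label{eq:sandwich}
\ord_x\fd\ge1\ \text{ and }\ \ord_x\ff=h\tbinom n{h+1}
\quad\Longrightarrow\quad\Z_p+p^2\cO_p\subset R_x\subset\Z_p+p\cO_p .
\end{equation}

Let $p$ be any prime and $R$ an order of $\cO_p$. A tuple $x\in R^g$ satisfies $R_x=R$ whenever it spans $R/(\Z_p+pR)\cong\F_p^m$. This happens with probability $\prod_{i=2}^n(1-p^{-i})\ge\frac12$. Since $\vol(R^g)=[\cO_p:R]^{-g}$, every set $\mathcal R$ of orders satisfies
\begin{equation}\label{eq:int}
\sum_{R\in\mathcal R}[\cO_p:R]^{-\sigma}\le2\int_{\{x\,:\,R_x\in\mathcal R\}}p^{(g-\sigma)\ord_xJ}\,\dd x\qquad(\sigma\in\mathbb R).
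\end{equation}

Choose a projective log resolution $Y\to X_K\otimes\Q$ of $J\fd\ff$, defined over $\Q$, which is an isomorphism away from the zero locus of $J$. Let $E_1,\dots,E_w$ be the $\Q$-irreducible components of the preimage of that locus. The geometric components of $E_i$ are conjugate, so they have the same log discrepancy and the same orders on $J$, $\fd$ and $\ff$. Write $e_i\ge1$, $A_i$ and $D_i=ge_i-A_i$ for their invariants.

We use two standard consequences of the $p$-adic change of variables formula. They go back to Igusa \cite{Ig} and Denef \cite[\S\S2--3]{De}; see \cite{VZ} for the case of ideals.

\smallskip\noindent
(I) \emph{For every $p$, the integral of $p^{(g-\sigma)\ord_xJ}$ over $\cO_p^g$ is finite if $\sigma e_i>D_i$ for all $i$.}

Indeed, the preimage of $\cO_p^g$ in $Y(\Q_p)$ is compact. In suitable local coordinates, the integrand times the Jacobian is a constant times a product of factors $|y_i|^{\sigma e_i-D_i-1}$.

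\smallskip\noindent
(II) \emph{For all but finitely many $p$, the following holds. Lift a point $x\in\cO_p^g$ at which $J$ does not vanish to $Y(\Z_p)$, and let $\bk(x)=(k_1,\dots,k_w)$ be its orders of contact with the $E_i$. Then $\ord_x\fa=\sum_ik_i\ord_{E_i}\fa$ for $\fa=J,\fd,\ff$, and}
\[
\vol\{x:\bk(x)=\bk\}\ll p^{-\sum k_iA_i}\qquad\textit{uniformly in $p$ and $\bk$.}
\]

Indeed, the resolution has good reduction at almost all $p$. Let $S=\{i:k_i>0\}$. The lift of $x$ reduces to one of the $O(p^{ng-|S|})$ points of $\bigcap_{i\in S}E_i$ over $\F_p$. The residue disc of that point is $(p\Z_p)^{ng}$, with coordinates in which $E_i=\{y_i=0\}$ for $i\in S$ and the Jacobian has absolute value $\prod_{i\in S}|y_i|^{A_i-1}$. So the disc contributes at most $p^{-(ng-|S|)}p^{-\sum k_iA_i}$.

\smallskip
Call $p$ \emph{good} if it is unramified in $K$ and both \eqref{eq:sandwich} and (II) hold. All but finitely many primes are good.

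\subsection{Proof of Theorem \ref{thm:B}}

By \eqref{eq:G0}, $D_i\le c_ne_i$ for all $i$. By \eqref{eq:int} and (I), every $\eta_{K,p}$ converges for $\sigma>c_n$. In particular, $a_K(p^e)\ll_\epsilon p^{(c_n+\epsilon)e}$ at each of the finitely many bad primes. At good primes, \eqref{eq:int} and (II) give the uniform bound
\[
a_K(p^e)\ll\sum_{\bk\,:\,\sum k_ie_i=e}p^{\sum k_iD_i}\le(e+1)^wp^{c_ne}.
\]
Multiplicativity and the divisor bound now give $a_K(k)\ll_\epsilon k^{c_n+\epsilon}$.

The lower bounds are those of Brakenhoff and Isham. For $\nu\ge1$, every lattice between $\Z_p+p^{2\nu}\cO_p$ and $\Z_p+p^\nu\cO_p$ is an order. The quotient of these two lattices is $(\Z/p^\nu)^m$. The graphs of the homomorphisms $(\Z/p^\nu)^{m-d}\to(\Z/p^\nu)^d$ therefore give
\[
a_K(p^{\nu(m+d)})\ge p^{\nu d(m-d)}.
\]
Choose $d$ attaining $c_n$ and let $\nu\to\infty$. This gives both lower bounds. \qed

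\subsection{Proof of Theorem \ref{thm:A}}

Write $\alpha=\alpha_n$ and $c=c_n$, and let $q$ be the denominator of $\alpha$. Fix $\delta_0$, depending only on $n$, with
\[
0<\delta_0<\min\Big(\frac1{8m},\frac{\alpha-c}{2q}\Big),
\]
and put $\sigma_0=\alpha-\delta_0$. Then $\sigma_0>(\alpha+c)/2$. We claim that
\begin{equation}\label{eq:gap}
D_i-\sigma_0e_i\le-\tfrac34\ \text{ if $E_i$ is critical},\qquad D_i-\sigma_0e_i<-1\ \text{ otherwise}.
\end{equation}
In the critical case, $D_i-\sigma_0e_i=-1+\delta_0e_i$, and $e_i\le2m$ by Proposition \ref{prop:crit}. Suppose $E_i$ is not critical. If $e_i>2/(\alpha-c)$, the claim follows from $D_i\le ce_i$. Otherwise $\delta_0e_i<1/q$. Since $D_i$ is an integer, Proposition \ref{prop:crit} gives $D_i-\alpha e_i\le-1-1/q$, and the claim follows.

\emph{The Euler factors.} Let $p$ be good. Call the following orders of $\cO_p$ \emph{special}:
\begin{itemize}
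\item $\cO_p$ itself;
\item if $n\le6$, the orders of index $p$;
\item if $n\ge6$, the orders of index $p^{m+d_n}$ lying between $\Z_p+p^2\cO_p$ and $\Z_p+p\cO_p$.
\end{itemize}
Suppose $\bk(x)$ is zero, or is the $i$-th unit vector with $E_i$ critical. Then $R_x$ is special, by Proposition \ref{prop:crit}, (II) and \eqref{eq:sandwich}. Hence \eqref{eq:int}, (II) and \eqref{eq:gap} give
\begin{equation}\label{eq:rest}
\sum_{R\text{ not special}}[\cO_p:R]^{-\sigma_0}
\ll\sum_{E_i\text{ not critical}}p^{D_i-\sigma_0e_i}+\sum_{\bk\,:\,\sum k_i\ge2}p^{-\frac34\sum k_i}\ll p^{-1-\epsilon}
\end{equation}
for some $\epsilon\in(0,\frac12]$ independent of $p$.

We now count the special orders. Those of index $p$ correspond to the Frobenius-stable unital subalgebras of codimension one in $\cO_p\otimes\overline\F_p\cong\overline\F_p^{\,n}$. Each unital subalgebra of codimension one is defined by the equality of two coordinates. So $a_K(p)$ is the number of two-element subsets of $[n]$ fixed by Frobenius, as in \cite[Proposition 1]{KMT}.

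The special orders of the third kind correspond to the subspaces of codimension $d_n$ in $\F_p^m$. There are $p^{d_n(m-d_n)}(1+O(1/p))$ of them. Thus, uniformly for $\Re s\ge\sigma_0$,
\[
\eta_{K,p}(s)=1+M_p(s)+O(p^{-1-\epsilon}),
\]
where
\[
M_p(s)=\mathbf 1_{n\le6}\,a_K(p)p^{-s}+\mathbf 1_{n\ge6}\,p^{d_n(m-d_n)-(m+d_n)s}=O(p^{-3/4}).
\]

\emph{Meromorphic continuation.} Let $K^{(2)}$ be the \'etale algebra attached to the Galois set of two-element subsets of $\operatorname{Hom}(K,\overline\Q)$. It is a product of $r_2$ number fields. At a good prime, the coefficient of $p^{-s}$ in its Dedekind zeta function is $a_K(p)$. Put
\[
Z(s)=\begin{cases}
\zeta_{K^{(2)}}(s),&n\le5,\\
\zeta_{K^{(2)}}(s)\,\zeta(7s-6),&n=6,\\
\zeta\big((m+d_n)s-d_n(m-d_n)\big),&n\ge7.
\end{cases}
\]
(Note that $d_6=2$.) At good primes and for $\Re s\ge\sigma_0$, the Euler factors of $Z$ satisfy $Z_p(s)^{-1}=1-M_p(s)+O(p^{-3/2})$. Hence
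\[
\eta_{K,p}(s)Z_p(s)^{-1}=1+O(p^{-1-\epsilon}).
\]
At each bad prime this product is bounded and holomorphic for $\Re s\ge\sigma_0$, by Theorem \ref{thm:B}. At every prime it is positive at $s=\alpha$. Consequently
\[
\eta_K(s)=Z(s)\Psi(s),\qquad\Psi(s)=\prod_p\eta_{K,p}(s)Z_p(s)^{-1},
\]
where $\Psi$ is bounded and holomorphic for $\Re s>\sigma_0$, and $\Psi(\alpha)>0$.

The only pole of $\eta_K$ in this half-plane is therefore at $s=\alpha$. Its order $\beta$ is $r_2$ for $n\le5$, is $r_2+1$ for $n=6$, and is $1$ for $n\ge7$. By the convexity bound for Dedekind zeta functions, $\eta_K$ grows polynomially in vertical strips there, with an exponent depending only on $n$.

\emph{Conclusion.} We apply the standard Tauberian theorem with remainder \cite[Theorem B]{PTZ}. Suppose a Dirichlet series with nonnegative coefficients converges for $\Re s>\alpha>0$, and continues to a larger half-plane with polynomial growth and a single pole, at $\alpha$. The theorem says that its partial sums equal the residue at $\alpha$ of the Perron integrand, up to a power-saving error. The saving depends only on the width of the continuation and the growth exponent. So, for some $\delta'=\delta'(n)>0$,
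\[
\sum_{k\le T}a_K(k)=\operatorname*{Res}_{s=\alpha}\frac{\eta_K(s)T^s}s+O(T^{\alpha-\delta'}).
\]
The residue is $T^\alpha$ times a polynomial in $\log T$ of degree $\beta-1$ with positive leading coefficient. For $n\ge7$ it equals
\[
\frac{\Psi(\alpha)}{(m+d_n)\alpha}\,T^\alpha=\frac{T^\alpha}{d_n(m-d_n)+1}\prod_p\Big(1-\frac1p\Big)\eta_{K,p}(\alpha).
\]
Taking $T=(B/|\disc K|)^{1/2}$ proves Theorem \ref{thm:A}. \qed

\end{document}
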